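# Vector valued modular forms of weight one and arithmeticity of ball quotients

Claude

*Autonomous unpublished manuscript*

## Introduction

Freitag and Salvati Manni [FS] described a module of vector valued modular forms for a Picard modular group of the three dimensional ball, following work of Cléry and van der Geer [CG] in dimension two. Both papers deal with particular congruence groups. For a general group and representation, the large weights of such a module are controlled by the Riemann–Roch theorem, but the small weights are not. We study the small weights for an arbitrary lattice $\Gamma\subset \mathrm{SU}(1,n)$, $n\ge2$.

Let $V$ be the standard representation, $L\subset V$ the tautological line bundle on the ball, and $E=(V/L)^*$. We write $M_{j,k}(\Gamma)$ for the space of modular forms with values in $S^jE\otimes L^k$ and call $k$ the weight. Since $\Omega^1=E\otimes L$, the case $j=1$ is that of twisted one-forms, such as the Rankin–Cohen brackets of [FS].

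Forms of weight one are the rarest. For congruence groups of hermitian forms over CM fields they are supplied by theta series ([BW, VIII], [BMM]). For non-congruence and non-arithmetic groups there is no such theory, and the only upper bounds known to us grow with $j$. Our main result, Theorem 6.2, holds for every lattice, cocompact or not.

*The dimension of $M_{j,1}(\Gamma)$ is an eventually periodic function of $j$. If it is non-zero for infinitely many $j$, then $\Gamma$ is arithmetic.*

For large $j$ the space $M_{j+1,1}(\Gamma)$ is isomorphic to $H^1(\Gamma,S^jV^*)$ (compare [KZ]). The symmetric powers of $V$ and $V^*$ are exactly the representations left out by Raghunathan's vanishing theorem [Ra]. So a cocompact non-arithmetic lattice has non-zero first cohomology for only finitely many irreducible representations.

This is an arithmeticity criterion of the same kind as the one by totally geodesic subvarieties ([BFMS], [BU]). The corresponding growth problem for lattices in $\mathrm{SL}(2,\mathbb C)$ is studied in [FGT] and [Fu]. We also show that, for any cocompact lattice, the cohomological forms of a singular weight $q<n$ grow no faster than theta series in $q$ variables (Theorem 6.4). We do not prove that the forms on a non-congruence group are themselves theta series.

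The proof is $p$-adic. Sect. 1 contains an algebraic statement about induced modules. In Sect. 2 and 3 we use the Ax–Schanuel theorem to obtain an abelian scheme over the ball quotient and two vanishing theorems. For the Deligne–Mostow groups such a scheme is due to [CW]; for a similar use of Ax–Schanuel see [ACZ]. In Sect. 4 and 5 we show that forms of weight one are determined by their restriction to an Igusa curve in characteristic $p$. Hence infinitely many of them generate a $p$-adic family. In Sect. 6 we apply a Galois automorphism to a member of this family. If $\Gamma$ is non-arithmetic, the result contradicts Sect. 3.

The use of Igusa towers goes back to [MW], [Hi] and [HT], and the use of $p$-adic towers to bound multiplicities to [CE]. No Hecke operators are needed here.

## 1. Induced modules over the Iwasawa algebra

Let $p$ be an odd prime and $T$ a free $\mathbb Z_p$-module of rank $n+1$. Put $G=\mathrm{GL}(T)$ and $T^\circ=T-pT$. Let $B_j$ be the lattice of homogeneous polynomials of degree $j$ on $T\otimes\mathbb Q_p$ that take integral values on $T$. The *corank* of a $p$-primary group is the $\mathbb Z_p$-rank of its Pontryagin dual.

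Let $\omega$ be the Teichmüller character and fix $a\in\mathbb Z/(p-1)$. Let $\Lambda$ be the factor of $\mathbb Z_p[[\mathbb Z_p^\times]]$ belonging to $\omega^a$. It is a power series ring in one variable. For $\kappa\in\mathbb Z_p$ the character $u\mapsto\omega(u)^a(u/\omega(u))^\kappa$ defines a homomorphism $\Lambda\to\mathbb Z_p$. We denote its kernel by $P_\kappa$.

Let $\mathcal C$ be the module of continuous functions $f:T^\circ\to\Lambda$ with $f(ut)=[u]f(t)$ for $u\in\mathbb Z_p^\times$. Then $\mathcal C_\kappa=\mathcal C/P_\kappa\mathcal C$ consists of the continuous $\mathbb Z_p$-valued functions that transform by the above character. We write $f_\kappa$ for the image of $f$. If $j\equiv a \bmod (p-1)$, then $B_j\subset\mathcal C_j$. In this section $j$ is always in this residue class.

**1.1 Lemma.** *Let $f\in\mathcal C$ and $e\ge1$. Then $f_j\in B_j+p^e\mathcal C_j$ for all large $j$.*

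*Proof.* We can assume that $f$ is supported where the coordinate $t_0$ is a unit. There we have $f_j=t_0^j\,g_j(t_1/t_0,\dots,t_n/t_0)$. Modulo $p^e$ only finitely many functions $g_j$ occur. By Mahler's theorem each of them is congruent to an integer valued polynomial $g$. For large $j$ the expression $t_0^jg(t/t_0)$ is a polynomial, and its values are divisible by $p^e$ when $p\mid t_0$. □

Let $\mathcal N$ be a discrete $p$-primary $\Lambda$-module whose Pontryagin dual $M$ is finitely generated. Let $I(\mathcal N)$ be the $G$-module of locally constant functions $f:T^\circ\to\mathcal N$ with $f(ut)=[u]f(t)$.

**1.2 Proposition.** *Let $\mathcal H\subset I(\mathcal N)$ be a $G$-stable subgroup. There is an integer $r\ge0$ with the following properties.*

1. *$\operatorname{Hom}_G(B_j,\mathcal H)$ has corank $r$ for almost all $j\equiv a$.*
2. *If $B\ne0$ is a $G$-stable submodule of finite rank of some $\mathcal C_\kappa$, then $\operatorname{Hom}_G(B,\mathcal H)$ has corank at least $r$.*

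*Proof.* Let $\mu$ be a character of $I(\mathcal N)$ that vanishes on $\mathcal H$, and let $f\in\mathcal C$. Define $\langle\mu,f\rangle\in M$ by $\nu\mapsto\mu(f\nu)$. This is $\Lambda$-linear in $f$. Let $M_0\subset M$ be generated by all these elements, and put
$$s=\operatorname{rank}M_0,\qquad r=\operatorname{rank}M/M_0.$$
The $\nu\in\mathcal N[P_\kappa]$ that are annihilated by $M_0$ form a group of corank at least $r$. Each of them gives a homomorphism $b\mapsto b\nu$ from $B$ to $\mathcal H$. This proves (2).

The coinvariants of $B_j$ under the stabilizer of a vector of $T^\circ$ have rank one. So, up to a finite group, every $G$-homomorphism $B_j\to I(\mathcal N)$ has the form $b\mapsto b\nu$ with $\nu\in\mathcal N[P_j]$. The corank in (1) is therefore the rank of the quotient of $M/P_jM$ by the elements $\langle\mu,f\rangle$ with $f_j\in B_j$.

For almost all $j$, the modules $M/P_jM$ and $M_0/P_jM_0$ have ranks $r+s$ and $s$, and the map between them has finite kernel. It remains to show that our elements span a submodule of rank $s$ of $M_0/P_jM_0$.

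If this fails infinitely often, it fails along a sequence of $j$ converging to some $\kappa\in\mathbb Z_p$. The localization of $\Lambda$ at $P_\kappa$ is a discrete valuation ring. Hence there are elements $\langle\mu_i,f^i\rangle$ and linear forms $l_k:M_0\to\Lambda$, $1\le i,k\le s$, such that
$$\delta=\det\big(l_k\langle\mu_i,f^i\rangle\big)$$
has a non-zero value at $\kappa$. Choose $e$ with $\delta(\kappa)\not\equiv0 \bmod p^e$. For $j$ far out in the sequence we have $\delta(j)\equiv\delta(\kappa)\bmod p^e$. By Lemma 1.1 we can change each $f^i$ by an element of $p^e\mathcal C$ so that $f^i_j\in B_j$. The new determinant is still non-zero at $j$, which is a contradiction. □

## 2. The conjugates of the standard representation

Let $V$ be a hermitian space of signature $(1,n)$, $n\ge2$. Let $\mathcal B$ be the ball of positive lines and $\Gamma\subset\mathrm{SU}(V)$ a lattice.

**2.1 Definition.** *For a partition $\lambda$ and an integer $k$, let $M_{\lambda,k}(\Gamma)$ be the space of $\Gamma$-invariant holomorphic sections of $S_\lambda E\otimes L^k$ on $\mathcal B$. Here $S_\lambda$ is the Schur functor.*

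We fix a sufficiently small neat normal subgroup $\Gamma'$ of finite index and put $\Delta=\Gamma/\Gamma'$ and $X=\Gamma'\backslash\mathcal B$. The variety $X$ has a normal projective compactification $X^*$ by finitely many cusps, on which a power of $L$ is ample. It also has a smooth toroidal compactification $\bar X$. The boundary $\partial$ of $\bar X$ is a disjoint union of abelian varieties with negative normal bundles [Mo].

Bundles are extended canonically to $\bar X$, so that $\Omega^1(\log\partial)=E\otimes L$. By the Koecher principle, modular forms are regular on $\bar X$. A general complete intersection curve $C\subset X^*$ lies in $X$, and $\pi_1(C)\to\pi_1(X)$ is onto.

We use the following consequences of the rigidity of $\Gamma$. They rest on work of Simpson and of Esnault–Groechenig; see [BU, Theorem 1.3.1] and [BFMS, Theorem 1.5].

* The traces of the adjoint representation are integers of a totally real field. Let $K_0$ be the field they generate.
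* The conjugates of the adjoint representation form a polarized integral variation of Hodge structure on $X$. Its algebraic monodromy group is the restriction of scalars from $K_0$ of a form of $\mathrm{PGL}(n+1)$.
* Every Galois conjugate $V_\sigma$ of $V$ carries a polarized complex variation of Hodge structure on $X$, unique up to a shift.

By uniqueness, $\Gamma$ respects these structures. So the traces on $V$ are integers of a CM field. Every Brauer class is split by a cyclotomic extension. Hence there is a CM field $K\subset\mathbb C$, Galois over $\mathbb Q$, and a $\Gamma$-stable $\mathcal O_K$-lattice $\mathfrak a$ with $V=\mathfrak a\otimes_{\mathcal O_K}\mathbb C$. From now on $\sigma\in\operatorname{Gal}(K/\mathbb Q)$.

By the criterion of Mostow and Vinberg (see [BU, §2]), $\Gamma$ is arithmetic if and only if $V_\sigma$ is unitary whenever $\sigma|K_0\ne\mathrm{id}$. We call a point of $X$ *generic* if it is Hodge generic for the integral variation.

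**2.2 Lemma.** *Let $H$ be $\mathrm{SL}(V_\sigma)$, or $\mathrm{SL}(V_\sigma)\times\mathrm{SL}(V)$ with $\sigma|K_0\neq \mathrm{id}$. Let $P\to X$ be the flat principal $H$-bundle of frames, and let $P'\subset P$ be an algebraic subvariety of codimension $c$. Suppose that $P'$ meets a horizontal leaf in a germ of dimension $d>0$ at a point above a generic point. Then $d\le n-c$.*

*Proof.* The connection has regular singularities, and its monodromy is Zariski dense in the semisimple group $H$. Suppose that $d>n-c$. The Ax–Schanuel theorem [BCFN, Theorem A] then says that the germ projects into a subvariety $Z\subset X$ whose monodromy is not Zariski dense in $H$.

But $Z$ contains a generic point. So its connected monodromy group for the integral variation is normal in that of $X$ [An], and the latter is $\mathbb Q$-simple. The group of $Z$ is not trivial, since a quasi-projective variety has no non-constant holomorphic map to the ball. Hence the two groups agree, a contradiction. □

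For non-unitary $V_\sigma$ we number the Hodge filtration so that $V_\sigma=F^0\ne F^1\ne0$. Put $Q_\sigma=V_\sigma/F^1$ and $E_\sigma=Q_\sigma^*\subset V_\sigma^*$. We omit $\sigma$ when it is the identity; in that case $F^1=L$.

**2.3 Lemma.** *Let $V_\sigma$ be non-unitary. For $x$ in a dense Zariski open subset of $X$, and all non-zero $w\in F^1_x$ and $v\in E_{\sigma,x}$, the covector $\langle\nabla w,v\rangle$ is non-zero. In particular $F^2=0$.*

*Proof.* Otherwise there is an algebraic multisection $([w],[v])$ over $X$ on which this covector vanishes. In a flat trivialization it gives a holomorphic map from an open subset of $\mathcal B$ to the flag manifold
$$\{([w],[v]);\ \langle w,v\rangle=0\},$$
which has dimension $2n-1$. The map annihilates the contact form $\langle dw,v\rangle$. So it has rank at most $n-1$, and its fibres have positive dimension.

The frames adapted to the multisection form a subvariety of codimension $2n-1$ of $P$. The fibres lift to intersections of this subvariety with leaves, which contradicts Lemma 2.2. The last statement follows from $\nabla F^2\subset F^1\otimes\Omega^1$. □

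So each non-unitary $V_\sigma$ has the types $(1,0)$ and $(0,1)$. In each complex conjugate pair of unitary $V_\sigma$ we give one member the type $(1,0)$ and the other the type $(0,1)$. Then $\mathfrak a$ becomes an integral variation of weight one. It is polarized by the trace of the invariant hermitian form, multiplied by a totally imaginary element of $K$ with suitable signs. We obtain the following result.

**2.4 Proposition.** *There is a $\Delta$-equivariant polarized abelian scheme $\pi:A\to X$ with an action of $\mathcal O_K$ such that $R^1\pi_*\mathbb Z=\mathfrak a$ and $R^1\pi_*\mathbb C=\bigoplus_\sigma V_\sigma$.*

We say that $\sigma$ is *of ball type* if $F^1V_\sigma$ is a line bundle $L_\sigma$. In that case Lemma 2.3 shows that the period map $x\mapsto L_{\sigma,x}\in\mathbb P(V_\sigma)$ is generically a local isomorphism.

## 3. Cohomology of large symmetric powers

Let $Y\to X$ be a finite étale covering, and let $W$ be a product of symmetric powers of the $V_\sigma$, of total degree $w$. Then $H^1(Y,W)$ is a direct summand of the cohomology of a fibre power of $A$. Its Hodge filtration comes from the logarithmic de Rham complex of $W$, whose spectral sequence degenerates at $E_1$ [Sa]. It is pure of weight $w+1$, because it injects into the cohomology of a complete curve. The complex conjugate of a non-unitary $V_\sigma$ is $V_\sigma^*$, with $F^1=E_\sigma$.

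The next lemma follows the method of infinitesimal invariants of Green and Voisin (see [Gr]).

**3.1 Lemma.** *Let $V_\sigma$ be non-unitary with $\operatorname{rank}E_\sigma\ge2$. Suppose that a class in $H^1(Y,S^jV_\sigma)$ is represented, on a dense Zariski open set $U$, by a closed holomorphic one-form with values in $F^1S^jV_\sigma$. Then the class is zero. In particular $F^2H^1(Y,S^jV_\sigma)=0$.*

*Proof.* Shrink $U$ so that Lemma 2.3 holds on it. Near $x_0\in U$ let $\Phi$ be a primitive of the form. Each $\Phi_x$ is a polynomial of degree $j$ on $V_\sigma^*$, and $d\Phi$ vanishes on $E_{\sigma,x}$. By Lemma 2.3 the projection
$$\{(x,v);\ 0\ne v\in E_{\sigma,x}\}\longrightarrow V_\sigma^*$$
is a submersion. The function $\Phi_x(v)$ is locally constant on its fibres. So it descends to the germ $\Psi$ of a holomorphic function on $V_\sigma^*$ along $E_{\sigma,x_0}-\{0\}$, homogeneous of degree $j$.

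Expand $\Psi$ in transversal linear coordinates. The coefficients of order $i$ are holomorphic on $E_{\sigma,x_0}-\{0\}$ and homogeneous of degree $j-i$. By Hartogs' theorem they are polynomials, and they vanish for $i>j$. Thus $\Psi\in S^jV_\sigma$, and $\Phi-\Psi$ is a primitive with values in $F^1$.

Such a primitive is unique, because the spaces $E_{\sigma,x}$ sweep out an open set. So the local primitives glue, and the class vanishes on $U$. Restriction to $U$ is injective on $H^1$. □

**3.2 Proposition.**

1. *If $F^1V_\sigma$ and $Q_\sigma$ both have rank at least two, then $H^1(X,S^jV_\sigma)=0$ for $j\ge2$.*
2. *If $\sigma$ is of ball type, there is a $j_1$ such that $F^1H^1(Y,S^jV_\sigma)=0$ for all $j\ge j_1$ and all $Y$.*

*Proof.* (1) Apply Lemma 3.1 to $V_\sigma$ and to its complex conjugate. Only Hodge types $(a,b)$ with $a,b\le1$ remain, and the weight is $j+1\geq 3$.

(2) Let $D$ be the divisor on which $E_\sigma\otimes L_\sigma\to\Omega^1_X$ degenerates. A class in $F^1H^1$ gives a section of the cokernel of
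$$\operatorname{gr}\nabla:\ S^{j-1}Q_\sigma\otimes L_\sigma\longrightarrow S^jQ_\sigma\otimes\Omega^1 .$$
The source is a direct summand of $S^jQ_\sigma\otimes E_\sigma\otimes L_\sigma$. So the cokernel maps to $S^jQ_\sigma\otimes E_\sigma\otimes L_\sigma(D)$, injectively outside $D$.

On a general curve $C$ the local system $V_\sigma$ is irreducible, so its Higgs bundle is stable of degree zero. The Higgs field kills $Q_\sigma$. Hence every subbundle of $Q_\sigma|C$ has slope at most $-1/n$. For large $j$, all subbundles of $S^jQ_\sigma\otimes E_\sigma\otimes L_\sigma(D)|C$ therefore have negative degree, and the same holds on any covering of $C$.

The curves $C$ cover a dense subset of $X$, so our section vanishes outside $D$. On an affine open set we can now change the representing form by an exact one so that it has values in $F^1$. Apply Lemma 3.1. □

We put
$$h(j)=\dim H^1(\Gamma,S^jV).$$
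This is also the dimension of $H^1(\Gamma,S^jV_\sigma)$ for every $\sigma$.

**3.3 Corollary.** *For large $j$ we have $\dim M_{j+1,1}(\Gamma)=h(j)$.*

*Proof.* By Proposition 3.2 and complex conjugation, $H^1(X,S^jV^*)$ has type $(j+1,0)$. So it is the space of sections of the kernel of the Koszul map
$$S^jE\otimes\Omega^1(\log\partial)\longrightarrow S^{j-1}E\otimes L^{-1}\otimes\Omega^2(\log\partial).$$
This kernel is $S^{j+1}E\otimes L$. Take $\Delta$-invariants. □

The next statement is the only place where non-arithmeticity enters.

**3.4 Proposition.** *Let $\sigma$ be of ball type with $\sigma|K_0\ne\mathrm{id}$, and let $N\ge1$. Then*
$$H^1(\bar X,\,S^jQ_\sigma\otimes S^NQ)=0\quad\text{for all large } j.$$

*Proof.* This group is $\operatorname{gr}^0_FH^1(X,S^jV_\sigma\otimes S^NV)$. By complex conjugation it suffices to show that every closed holomorphic one-form $\eta$ with values in $S^jE_\sigma\otimes S^NE$ vanishes.

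We work near a generic point $x_0$ at which the period map of $\sigma$ is a local isomorphism. Choose coordinates such that $L_\sigma$ is spanned by $(1,x_1,\dots,x_n)$. Then $E_\sigma$ has the basis $\ell_a=v_a-x_av_0$, and $\nabla\ell_a=-v_0\,dx_a$. The equation $\nabla\eta=0$ splits into the terms with and without $v_0$. Together they say that
$$\eta=\sum_{b}\sum_{|\beta|=j}c_{\beta+e_b}(x)\frac{\ell^\beta}{\beta!}\,dx_b,\qquad \partial_ac_{\beta+e_b}=\partial_bc_{\beta+e_a}.\tag{$*$}$$
The coefficients $c_\alpha(x)$ lie in the subspace $S^NE_x$ of the constant space $S^NV^*$.

Consider homogeneous polynomials $s=\sum_{|\gamma|=d}s_\gamma(x)\xi^\gamma$ in $n$ variables, with holomorphic coefficients in $S^NV$ and $d\le j+1$. Say that $s$ *annihilates* $\eta$ if
$$\sum_\gamma\langle s_\gamma,c_{\gamma+\beta}\rangle=0\quad\text{for all }|\beta|=j+1-d .$$
The sections of $F^1S^NV$, taken with degree $0$, annihilate $\eta$. If $s$ annihilates $\eta$ and $d\le j$, then so do $\xi_as$ and
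$$D_{ab}s=(\xi_b\partial_a-\xi_a\partial_b)s.$$
To see the latter, differentiate the identity for $\beta+e_b$ by $x_a$ and the identity for $\beta+e_a$ by $x_b$. Then subtract and use $(*)$.

Let $\mathcal S$ be the graded $\mathcal O[\xi]$-module generated by the sections of $F^1S^NV$ and their iterated images under the $D_{ab}$. It does not depend on $j$. We claim that for each $\xi\ne0$ its values at $(x_0,\xi)$ span $S^NV$.

These values span the same space as the $F^1_yS^NV$, where $y$ runs through the hyperplane $\xi\cdot(y-x_0)=0$ near $x_0$. Suppose this space is proper. Then some non-zero polynomial of degree $N$ on $V$ has zero derivative in all the directions $L_y$. So the $L_y$ lie in a fixed hyperplane of $V$. The $L_{\sigma,y}$ lie in a fixed hyperplane of $V_\sigma$ by construction. Thus a subvariety of codimension two of the frame bundle meets a leaf in dimension at least $n-1$. This contradicts Lemma 2.2 and proves the claim.

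By the Nullstellensatz and Nakayama's lemma, $\mathcal S$ contains near $x_0$ all polynomials of some degree $d_0$. For $j+1\ge d_0$ all $c_\alpha$ must then vanish. □

## 4. Reduction modulo $p$

Mumford's construction [FC, VI.1] gives a projective log smooth extension $\bar A\to\bar X$ of $A$. (If the polarization is not principal, one normalizes along an isogeny.) We spread out the following data over a finitely generated smooth ring $R$ with $\mathcal O_K\subset R\subset\mathbb C$:

* the varieties $C\subset X\subset\bar X\to X^*$;
* the schemes $A\subset\bar A$ and the semi-abelian extensions of $A$ and its dual;
* the actions of $\Delta$ and $\mathcal O_K$ on $A$;
* the isomorphism $E\otimes L=\Omega^1(\log\partial)$.

We may enlarge $R$ at any time. Let $\mathfrak o$ be the ring of integers of the maximal unramified extension of $\mathbb Q_p$, and $\mathbb F$ its residue field. For almost all $p$ there is an embedding $R\to\mathfrak o$ with image in a finite extension of $\mathbb Z_p$. We fix an odd such $p$ that splits completely in $K$ and does not divide $|\Delta|$, together with an embedding, and call it *admissible*.

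We obtain a model $\mathcal X$ over $\mathfrak o$ with special fibre $X_{\mathbb F}$, and we identify its geometric generic fibre with $X$. We have $\mathfrak a\otimes\mathbb Z_p=\bigoplus T_\sigma$, and we write $T=T_{\rm id}$. Correspondingly,
$$R^1\pi_*\mathbb Z/p^r=\bigoplus_\sigma\mathcal U_{\sigma,r}$$
on $\mathcal X$. These are constructible sheaves whose stalks are free over $\mathbb Z/p^r$. We put $\mathcal U_\sigma=\mathcal U_{\sigma,1}$.

Let $\mathcal G$ be the summand of $A[p^\infty]$ that belongs to $\sigma=\mathrm{id}$. It has dimension one, height $n+1$ and Tate module $T^\vee$. Its Kodaira–Spencer map is an isomorphism. So at each closed point of $X_{\mathbb F}$ it is the universal deformation, and the theory of [Dr, §4] and [HT, II.1, II.2] applies.

Let $Z_i\subset X_{\mathbb F}$ be the locus where $\mathcal U$ has rank at most $i$. Then $Z_n=X_{\mathbb F}$, each $Z_i$ is smooth of dimension $i$, and $Z_{i-1}$ is cut out in $Z_i$ by a Hasse invariant. This is a section of a positive power of $L$.

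A *Frobenius bundle* is a vector bundle $\mathcal E$ in characteristic $p$ with a $p$-linear endomorphism $\varphi$. There is an exact sequence of étale sheaves
$$0\to\mathcal E^\varphi\to\mathcal E\xrightarrow{\varphi-1}\mathcal E\to0.$$
The stalks of $\mathcal E^\varphi$ are the fixed vectors in the fibres. Hence $\mathcal E\mapsto\mathcal E^\varphi$ commutes with restriction, tensor products, Schur functors and truncated symmetric powers. We have $\mathcal U_\sigma=Q_\sigma^\varphi$. For a finite flat map $\rho$ we have $\rho_*\mathbb F_p=(\rho_*\mathcal O)^\varphi$.

On $\bar X_{\mathbb F}$ the bundle $Q_\sigma$ is a summand of the Lie algebra of the dual semi-abelian scheme, and $\varphi$ is the $p$-th power map. If $\sigma$ is of ball type, then $\varphi$ is bijective along $\partial$. Indeed, the local monodromy is a transvection, so the toric part has rank one over $\mathcal O_K$. It accounts for all of $L_\sigma$, and the $\sigma$-part of the abelian quotient has $F^1=0$. In particular $Z_{n-1}$ is an ample divisor of $X^*_{\mathbb F}$ that avoids the cusps.

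**4.1 Lemma.** *For a Frobenius bundle $\mathcal E$ on $X_{\mathbb F}$, the restriction*
$$H^q(X_{\mathbb F},\mathcal E^\varphi)\to H^q(Z_q,\mathcal E^\varphi)$$
*is injective for $q=1$. If $X$ is compact, it is injective for $1\le q<n$.*

*Proof.* We restrict from $Z_i$ to $D=Z_{i-1}$, where $i>q$. The coherent cohomology in degree $q-1$ is finite dimensional, so $H^q(\mathcal E^\varphi)$ is the group of $\varphi$-fixed classes in $H^q(\mathcal E)$.

A fixed class that vanishes on $D$ comes from $H^q(\mathcal E(-D))$. Applying powers of $\varphi$, we see that it comes from $H^q(\mathcal E(-p^aD))$ for every $a$. If $Z_i$ is projective, this group is zero for large $a$.

There remains the case $q=1$, $i=n$. The class defines an extension $\mathcal E'$ of $\mathcal O$ by $\mathcal E$, which splits on $p^aD$. The direct image of $\mathcal E'$ on $X^*_{\mathbb F}$ is reflexive. By the lemma of Enriques–Severi–Zariski, the splitting section extends to $X_{\mathbb F}$ when $a$ is large. Its image in $\mathcal O$ is constant, hence equal to $1$. □

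**4.2 Lemma.** *Let $\mathcal Y\to\mathcal X$ be finite, and étale on the generic fibre. Let $\mathcal F$ be a constructible sheaf on $\mathcal Y$ that is locally constant on the generic fibre. A class in $H^1(\mathcal Y,\mathcal F)$ that vanishes on the special fibre vanishes on the generic fibre.*

*Proof.* By proper base change it vanishes over the model of $C$. Now use that $\pi_1(C)\to\pi_1(X)$ is onto. □

We need one particular covering. Put $\mathfrak o'=\mathfrak o[\varpi]$ with $\varpi^{p-1}=-p$. Let $Y_1\to X$ be the covering by the non-zero points of $\mathcal G[p]$. Let $\mathcal Y_1\subset\bar{\mathcal Y}_1$ be the normalizations of $\mathcal X_{\mathfrak o'}\subset\bar{\mathcal X}_{\mathfrak o'}$ in it.

**4.3 Lemma.** *The scheme $\mathcal Y_1$ is strictly semistable over $\mathfrak o'$. Near the boundary, both $\bar{\mathcal Y}_1$ and its boundary divisor are smooth over $\mathfrak o'$.*

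*Let $Y^0$ be the reduced locus in the special fibre where the point of $\mathcal G[p]$ is zero. It is finite and flat over $X_{\mathbb F}$, with one point above each point of $Z_{n-1}$. Its complement in the special fibre is the complement of the zero section in $\mathcal G[p]$.*

*Proof.* Choose a parameter $z$ of the formal group with $[\zeta](z)=\zeta z$ for $\zeta^{p-1}=1$. Then
$$[p](z)=z(p+z^{p-1}y),$$
where $y$ reduces to the Hasse invariant modulo $(p,z)$. So $y$ is a unit at the ordinary points and part of a coordinate system at the other points.

The normalization of $z^{p-1}y=\varpi^{p-1}$ is given by $zz'=\varpi$ and $z'^{\,p-1}=y$. It is semistable. The locus $Y^0=\{z=0\}$ is obtained by taking a $(p-1)$-st root of the Hasse invariant.

At a non-zero point of the special fibre, $\mathcal G[p]$ is given by $[p](z)=v$, where $v$ is one of Drinfeld's coordinates on the deformation space. So it is smooth there.

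At a boundary point, Mumford's construction presents $\mathcal G[p]$ as an extension of $(\mathbb Z/p)^n$ by $\mu_p$. Its Kummer parameters have the form $ut^e$, where $u$ is a unit and $t$ is an equation of $\partial$. By the Kodaira–Spencer isomorphism, their logarithmic differentials form a basis of $\Omega^1(\log\partial)$.

So each component of the covering is either trivial or given by a $p$-th root of an element $ut^e$ whose logarithmic differential does not vanish at the point. If $p\nmid e$, this amounts to a $p$-th root of an equation of $\partial$. If $p\mid e$, it is a $p$-th root of a coordinate along $\partial$. In both cases the result is smooth, with smooth boundary. □

**4.4 Proposition.** *Let $\mathcal Y$ be $\mathcal X$ or $\mathcal Y_1$, with geometric generic fibre $Y$. Assume that $F^1H^q(Y,S_\lambda V_\sigma)=0$. Then there is an $s$ such that, for every $r$, the reduction modulo $p^r$ of each class in $p^sH^q(Y,S_\lambda T_\sigma)$ comes from $H^q(\mathcal Y,S_\lambda\mathcal U_{\sigma,r})$.*

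*Proof.* Put $j=|\lambda|$ and let $\mathcal P$ be the $j$-th fibre power of $A$ over $\mathcal Y$. It has a projective strictly semistable compactification $\bar{\mathcal P}$. To obtain it, pull back the logarithmic fibre power of $\bar A$ to $\bar{\mathcal Y}$. Near the boundary this is log smooth over the base ring with its trivial log structure, and a toric resolution [Ni] makes it smooth there. Let $P\subset\bar P$ be the geometric generic fibres.

The space $H=H^q(Y,S_\lambda T_\sigma)\otimes\mathbb Q$ is cut out of $H^{q+j}(P,\mathbb Q_p)$ by a $\mathbb Q_p$-linear combination of endomorphisms of $\mathcal P$. By the de Rham comparison theorem [Be] and our assumption, its only Hodge–Tate weight is $0$. Restriction from $\bar P$ to $P$ is bijective on $\operatorname{gr}^0_F$. Therefore $H^{q+j}(\bar P,\mathbb Q_p)\to H$ is onto.

The source of this map is semistable [Ts], so $H$ is semistable too. By weak admissibility its only Frobenius slope is $0$. Hence the part of slope $0$ of the source already maps onto $H$.

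For a proper strictly semistable scheme, the part of slope $0$ is the space of inertia invariants, and specialization identifies it with the étale $\mathbb Q_p$-cohomology of the special fibre [Wu, Proposition 1.1, Theorem 1.1]. By proper base change, a lattice in $H$ thus comes from compatible systems of classes in $H^{q+j}(\mathcal P,\mathbb Z/p^r)$.

Multiplication by $2$ acts as $2^b$ on the $b$-th direct image of $\mathbb Z/p^r$ on $\mathcal Y$. So the Leray spectral sequence splits up to a power of $p$ that is independent of $r$, compatibly with restriction to $Y$. Finally we project the $j$-th direct image to its quotient $S_\lambda\mathcal U_{\sigma,r}$. □

## 5. The Igusa curves

Let $p$ be admissible and put $G=\mathrm{GL}(T)$. Let $\mathcal X_m\to\mathcal X$ be the scheme of Drinfeld level structures $T^\vee/p^m\to\mathcal G[p^m]$. It is regular, and finite and flat over $\mathcal X$. Its geometric generic fibre $X_m$ is the covering that belongs to $\Gamma'\to\mathrm{GL}(T/p^m)$. The actions of $G$ and $\Delta$ on it commute. We consider the $G$-modules
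$$\mathcal H_0=\varinjlim H^1(\mathcal X_m,\mathbb Q_p/\mathbb Z_p)^\Delta,\qquad\mathcal H_1=\varinjlim H^1(X_m,\mathbb Q_p/\mathbb Z_p)^\Delta .$$

Over the curve $Z_1-Z_0$ the étale quotient of $\mathcal G$ has height one. The generators of its $p^m$-torsion form an étale $(\mathbb Z/p^m)^\times$-covering $\mathrm{Ig}_m$, the Igusa curve. Put
$$\mathcal N=\varinjlim H^1_c(\mathrm{Ig}_m,\mathbb Q_p/\mathbb Z_p).$$
The group $1+p\mathbb Z_p$ has cohomological dimension one. So its invariants in $\mathcal N[p]$ form a quotient of the finite group $H^1_c(\mathrm{Ig}_1,\mathbb F_p)$. By Nakayama's lemma the dual of $\mathcal N$ is finitely generated over $\mathbb Z_p[[\mathbb Z_p^\times]]$. Hence Sect. 1 applies to each of the $p-1$ components of $\mathcal N$.

**5.1 Lemma.** *There is a $G$-stable subgroup $\mathcal H\subset I(\mathcal N)$ with a surjection $\mathcal H\to\mathcal H_0$, on whose kernel $G$ acts trivially.*

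*Proof.* Let $Z_{1,m}$ be the inverse image of $Z_1$ in $\mathcal X_m$. We first show that restriction from $\mathcal X_m$ to $Z_{1,m}$ is injective on $H^1(\,\cdot\,,\mathbb Q_p/\mathbb Z_p)$. It suffices to check this on the $p$-torsion $H^1(\,\cdot\,,\mathbb F_p)$. There it follows from Lemmas 4.1 and 4.2 and the normality of $\mathcal X_m$.

The points of $\mathcal X_m$ above $x\in X(\mathbb F)$ are the surjections $T^\vee/p^m\to\mathcal G_x[p^m](\mathbb F)$. So there is one point above each point of $Z_0$. Above $Z_1-Z_0$ we get, up to a universal homeomorphism, the quotient of $(T^\circ \bmod p^m)\times\mathrm{Ig}_m$ by $(\mathbb Z/p^m)^\times$.

The limit of $H^1_c$ of these open curves is $I(\mathcal N)$. It maps onto $\varinjlim H^1(Z_{1,m})$, and the kernel is a quotient of $H^0(Z_0)$. Let $\mathcal H$ be the inverse image of $\mathcal H_0$. □

For $N\not\equiv0 \bmod (p-1)$, let $J_N$ be the space of $\mathbb Q_p$-valued functions $g$ on $T^\vee/p$ with $g(uy)=\omega(u)^Ng(y)$ for $u\in\mathbb F_p^\times$.

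**5.2 Proposition.** *There are integers $r_a\ge0$, indexed by $a\in\mathbb Z/(p-1)$, such that*

1. *$h(j)=r_j$ for all large $j$;*
2. *$\dim H^1(\Gamma,S^jT\otimes J_N)\ge r_{j+N}$ for all $j\ge1$ and $N\not\equiv0$.*

*Proof.* Let $r_a$ be the number that Proposition 1.2 attaches to the $a$-th component of $\mathcal H$. Let $I_N$ be the lattice of $\mathbb Z_p$-valued functions on $T/p$ with character $\omega^N$. The finite Fourier transform identifies $I_N^\vee\otimes\mathbb Q$ with $J_N$. Multiplication of functions embeds $B_j\otimes I_N$ into the module $\mathcal C_j$ for the component $a=j+N$.

Let $B$ be $B_j$ or $B_j\otimes I_N$, with $j\ge1$. The closure $\bar\Gamma$ of $\Gamma$ in $\mathrm{SL}(T)$ is Zariski dense, hence open. By the theorems of Lazard and Whitehead, the groups $H^i(\bar\Gamma,B^\vee\otimes\mathbb Q_p/\mathbb Z_p)$ are finite. The Hochschild–Serre sequence therefore gives
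$$\operatorname{corank}\operatorname{Hom}_G(B,\mathcal H_1)=\dim H^1(\Gamma,B^\vee\otimes\mathbb Q).$$

The kernel of $\mathcal H_0\to\mathcal H_1$ embeds into the Galois cohomology of $\varinjlim H^0(X_m)$. So an open subgroup of $\mathrm{SL}(T)$ acts trivially on it. The coinvariants of $B$ under such a subgroup are finite. The element $1+p$ of the centre acts on $B$ by a scalar different from $1$, and it acts trivially on the kernel in Lemma 5.1. Together these facts give
$$\operatorname{corank}\operatorname{Hom}_G(B,\mathcal H)=\operatorname{corank}\operatorname{Hom}_G(B,\mathcal H_0)\le\dim H^1(\Gamma,B^\vee\otimes\mathbb Q).$$
Now (2) follows from Proposition 1.2.

For (1) we must show that equality holds for $B=B_j$ and large $j$. By Propositions 3.2 and 4.4, every class in $p^sH^1(\Gamma,S^jT)$ comes, modulo $p^r$, from $H^1(\mathcal X,S^j\mathcal U_{{\rm id},r})^\Delta$.

On the generic fibre of $\mathcal X_r$ the sheaf $\mathcal U_{{\rm id},r}$ is the constant sheaf $T/p^r$. Since $\mathcal X_r$ is normal, this identification extends to a $G$-equivariant map from $\mathcal U_{{\rm id},r}$ to the constant sheaf on all of $\mathcal X_r$. So each of our classes comes from a $G$-invariant element of $S^jT\otimes\mathcal H_0$. As $s$ does not depend on $r$, the image of $\operatorname{Hom}_G(B_j,\mathcal H_0)$ in $\operatorname{Hom}_G(B_j,\mathcal H_1)$ has full corank. □

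## 6. The main theorem

**6.1 Proposition.** *Let $\sigma$ be of ball type with $\sigma|K_0\ne\mathrm{id}$, and let $N\ge1$. Let $j$ be so large that Propositions 3.2 (2) and 3.4 apply. After enlarging $R$, we have*
$$H^1(\Gamma,S^jT_\sigma\otimes J_N)=0$$
*for every admissible $p>N+1$.*

*Proof.* Put $\mathcal E=S^jQ_\sigma\otimes S^NQ$. By Proposition 3.4 we can enlarge $R$ so that $H^1(\bar X_{\mathbb F},\mathcal E)=0$.

We first show that $H^1(X_{\mathbb F},\mathcal E^\varphi)=0$. This is clear if $X$ is compact. In general $H^1(X_{\mathbb F},\mathcal E)$ embeds into $\varinjlim H^1(\mathcal E(m\partial)/\mathcal E)$. Since $\varphi$ is bijective along $\partial$, the bundle $\mathcal E|\partial$ becomes trivial on an étale covering. So $\mathcal E_m=\mathcal E(m\partial)|\partial$ has no sections for $m\ge1$. A non-zero class therefore has a well-defined pole order $m\geq 1$ and a non-zero leading term in $H^1(\partial,\mathcal E_m)$.

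The map $\varphi:\mathcal E_m\to\mathcal E_{pm}$ is injective. By the canonical connection, its cokernel embeds into $\mathcal E_{pm}\otimes\Omega^1_\partial$. This bundle has no sections, because $\Omega^1_\partial$ is trivial. Hence $\varphi$ is injective on leading terms and multiplies the pole order by $p$. So it fixes no non-zero class.

Now let $\rho$ be the projection from the special fibre of $\mathcal Y_1$ to $X_{\mathbb F}$. A subscript $N$ will denote the part on which $\mathbb F_p^\times$ acts by $\omega^N$. By Lemma 4.3 there is an exact sequence
$$0\to\mathcal J\to(\rho_*\mathbb F_p)_N\to\mathcal J'\to0 .$$
Here $\mathcal J'$ comes from $Y^0$. It belongs to a Frobenius bundle and vanishes on $Z_{n-1}$, hence on $Z_1$.

The stalk of $\mathcal J$ at $x$ consists of the functions of weight $N$ on $\mathcal G_x[p](\mathbb F)=\mathcal U_x^\vee$. We filter these functions by their degree as polynomials. The graded pieces are the truncated symmetric powers of $\mathcal U$ of degrees $N+i(p-1)$, $i\ge0$. They belong to Frobenius bundles. For $i\ge1$ the degree is at least $p$, so they vanish on $Z_1$, where $\mathcal U$ has rank at most one. For $i=0$ we get $S^N\mathcal U$.

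Tensor all these pieces with $S^j\mathcal U_\sigma$. By Lemma 4.1, those that vanish on $Z_1$ have no first cohomology. The remaining one is $\mathcal E^\varphi$, which we have just treated. So $H^1(S^j\mathcal U_\sigma)_N$ vanishes on the special fibre of $\mathcal Y_1$. By induction the same holds for $S^j\mathcal U_{\sigma,r}$ and every $r$.

By Lemma 4.2, the group $H^1(\mathcal Y_1,S^j\mathcal U_{\sigma,r})_N$ then restricts to zero on $Y_1$. Propositions 3.2 (2) and 4.4 now show that $H^1(Y_1,S^jT_\sigma)_N$ is a torsion group. After tensoring with $\mathbb Q$, this group is $H^1(\Gamma',S^jT_\sigma\otimes J_N)$. □

We come to the main result.

**6.2 Theorem.** *Let $\Gamma$ be any lattice in $\mathrm{SU}(1,n)$, $n\ge2$.*

1. *The dimensions of $M_{j,1}(\Gamma)$ and of $H^1(\Gamma,S^jV)$ are eventually periodic functions of $j$. In particular they are bounded.*
2. *If $\Gamma$ is not arithmetic, both spaces are zero for all large $j$. So the space $\bigoplus_jM_{j,1}(\Gamma)$ has finite dimension.*

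*Proof.* By Corollary 3.3 it suffices to consider $h(j)$. Part (1) is Proposition 5.2 (1), applied to one admissible prime.

For (2), assume that $\Gamma$ is not arithmetic and that $h(j)\ne0$ infinitely often. By (1) there is a progression $j_0+N\mathbb N$, $N\ge1$, on which $h$ is positive.

By the Mostow–Vinberg criterion there is a non-unitary $V_\sigma$ with $\sigma|K_0\ne\mathrm{id}$. By Proposition 3.2 (1), one of its two Hodge numbers equals $1$. Replacing $\sigma$ by its complex conjugate if necessary, we can assume that it is of ball type. Fix a large $j$ in the progression, and then a prime $p$ as in Proposition 6.1.

The representations $S^jT\otimes J_{N'}$ of $\Gamma$ are defined over the number field $K(\mu_{p-1})\subset\mathbb Q_p$. Extend $\sigma$ to an automorphism of this field. It sends $\omega$ to a power $\omega^b$, where $b$ is prime to $p-1$. Choose $b'>0$ with $bb'\equiv1 \bmod (p-1)$ and put $N'=b'N$. Then $S^jT_\sigma\otimes J_N$ is the Galois conjugate of $S^jT\otimes J_{N'}$. Propositions 6.1 and 5.2 (2) give
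$$0=\dim H^1(\Gamma,S^jT_\sigma\otimes J_N)=\dim H^1(\Gamma,S^jT\otimes J_{N'})\ge r_{j+N'}.$$

On the other hand, the integers $j+N'+tN(p-1)$, $t\ge0$, all lie in the progression. So $r_{j+N'}>0$ by Proposition 5.2 (1). This is a contradiction. □

For cocompact $\Gamma$, Raghunathan [Ra] proved that $H^1(\Gamma,W)=0$ for every irreducible representation $W$ other than the $S^jV$ and their duals. Hence we obtain the following consequence.

**6.3 Corollary.** *Let $\Gamma\subset\mathrm{SU}(1,n)$, $n\ge2$, be a cocompact lattice. If $H^1(\Gamma,W)\ne0$ for infinitely many irreducible finite dimensional representations $W$ of $\mathrm{SU}(1,n)$, then $\Gamma$ is arithmetic.*

The boundedness extends to the higher singular weights. Theta series of weight $q$ are built from automorphic forms on a compact group $\mathrm U(q)$. At a fixed level, the number of those of type $\mu$ is at most a constant times $\dim S_\mu\mathbb C^q$. The same bound holds for all forms and without any arithmetic assumption.

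**6.4 Theorem.** *Let $\Gamma\subset\mathrm{SU}(1,n)$ be a cocompact lattice and let $1\le q<n$. There is a constant $c$ such that*
$$\dim M_{\mu,q}(\Gamma)\le c\,\dim S_\mu\mathbb C^q$$
*for all partitions $\mu_1>\dots>\mu_q>1$.*

*Proof.* Put $\lambda_i=\mu_i-1$. By [VZ], cohomology of degree $q<n$ and bidegree $(a,b)$ occurs only if the highest weight of the coefficients has $n+1-q\geq 2$ equal consecutive entries, with $a$ entries on one side and $b$ on the other. For our $\lambda$ the equal entries must be the zeros.

By the decomposition of [Zu], the space $H^q(X,S_\lambda V^*)$ therefore consists of holomorphic $q$-forms with values in $S_\lambda E$, and it equals $M_{\mu,q}(\Gamma')$. Its complex conjugate satisfies $F^1H^q(X,S_\lambda V)=0$.

Fix an admissible prime. The length of $H^q(\mathcal X,S_\lambda\mathcal U_{{\rm id},r})$ is at most $r\dim H^q(X_{\mathbb F},S_\lambda\mathcal U)$. Letting $r\to\infty$ in Proposition 4.4 and then using Lemma 4.1, we get
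$$\dim M_{\mu,q}(\Gamma)\le\dim H^q(X_{\mathbb F},S_\lambda\mathcal U)\le\dim H^q(Z_q,S_\lambda\mathcal U).$$

The sheaf $S_\lambda\mathcal U$ vanishes on $Z_{q-1}$. On $Z_q-Z_{q-1}$ it is the local system attached to the representation $S_\lambda\mathbb F_p^q$ of $\mathrm{GL}(q,\mathbb F_p)$. This representation has at most $\dim S_\mu\mathbb C^q$ composition factors. The group has only finitely many irreducible representations over $\mathbb F_p$. We can take for $c$ the largest dimension of $H^q_c(Z_q-Z_{q-1},\,\cdot\,)$ among them. □
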